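\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Di}{\mathbb D}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\hR}{\widehat{\mathbb R}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Ima}{\operatorname{Im}}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{D}[Th]{Definition}
\newtheorem{Proposition}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem*{tha}{Theorem 1}
\newtheorem*{thb}{Theorem 2}
\newtheorem*{thc}{Theorem 3}
\newtheorem*{thd}{Theorem 4}

\begin{document}

\title{Rectifiable Curves in Semi-Hyperbolic Julia Sets}
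\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a semi-hyperbolic Julia set other than the sphere contains a rectifiable curve only if an iterate of the map is a quotient of a real rational map, and that all smooth arcs in such a set are algebraic.
\end{abstract}


\maketitle

\section{Main Results}
\subsection{} Which Julia sets contain smooth, or merely rectifiable, curves, and what are these curves? This is the question studied in the paper. Throughout, $f$ is a rational map of degree $d\ge 2$ of the Riemann sphere $\hC$, $f^n$ is its $n$th iterate, $J(f)$ is its Julia set, and $\hR:=\R\cup\{\infty\}$. Curves are nonconstant, and continua have more than one point. One source of smooth curves in Julia sets is real dynamics.

\begin{D}\label{def1}
An arc of real type for $f$ is a set $G(I)$, where $I$ is a nondegenerate closed arc of $\hR$ or the whole of $\hR$, and $G$ is a nonconstant rational function such that
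\[
f^p\circ G=G\circ R
\]
for some $p\ge 1$ and some rational function $R$ with real coefficients.
\end{D}

Such arcs are algebraic, but they need not lie on circles, see \cite{Mu}, \cite{Su}.

Special cases of the question go back to Fatou \cite{F}. He showed that a Julia set which is locally a smooth arc is a circle or a circular arc, and he closed his memoir with the problem of invariant analytic curves. It is now known that $J(f)$ lies on a circle as soon as a relatively open part of it lies on a smooth curve \cite{BeE}, \cite{ES}. The alternative ``analytic, or of Hausdorff dimension greater than one'' was established for connected polynomial Julia sets \cite{Z}, for Julia sets that are Jordan curves \cite{H}, for boundaries of simply connected attracting basins \cite{P}, for nontrivial periodic components of polynomial Julia sets \cite{PZ} (in response to a question of Bishop), and recently for all connected Julia sets \cite{GX}. Eremenko \cite{E2} proved that an invariant analytic Jordan curve in $J(f)$ which contains a repelling periodic point, and on which $f$ is not injective, is algebraic unless $f$ is a Latt\`es map.

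All these results concern sets that are invariant or relatively open in $J(f)$. They do not apply to an arc crossing a Sierpi\'nski carpet Julia set, or to an arc in a wandering component. The images of such an arc may a priori be unrelated to each other and accumulate on a Cantor set of curves, as does happen for Latt\`es maps. To our knowledge, the question has been open even for hyperbolic maps. We answer it for the following larger class.

\begin{D}\label{def2}
A nonempty compact set $\Lambda\subset J(f)$ with $f(\Lambda)\subset\Lambda$ is called semi-hyperbolic if it contains no parabolic periodic point and does not meet the $\omega$-limit set of any recurrent critical point. The map $f$ is called semi-hyperbolic if $J(f)$ is.
\end{D}

Hyperbolic maps and postcritically finite maps are semi-hyperbolic. We call $f$ {\em exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. Iterates of a nonexceptional map are nonexceptional, see \cite{Mi}.

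\subsection{Expansion, Symmetries and Semiconjugacies}
Four known theorems enter the proof of the main result. The first is due to Ma\~n\'e \cite[Theorem II]{Ma}.

\begin{tha}
Suppose $y\in J(f)$ is not a parabolic periodic point and is not in the $\omega$-limit set of a recurrent critical point. For every $\varepsilon>0$ there are a neighbourhood $U$ of $y$ and an integer $N$ such that, for all $n\ge 0$, each component $W$ of $f^{-n}(U)$ has spherical diameter at most $\varepsilon$ and $\deg (f^n|_W)\le N$.
\end{tha}

The second is Levin's theorem \cite{L}, see also \cite[Theorem 2.1]{DFG}. Here $\mu$ is the measure of maximal entropy of $f$, so that $f^*\mu=d\cdot\mu$.

\begin{thb}
Let $U$ be a domain meeting $J(f)$. Suppose there is an infinite normal family of holomorphic maps $\sigma:U\to\hC$, without constant limit functions, such that $\sigma^{-1}(J(f))=J(f)\cap U$ and $\sigma^*\mu$ is proportional to $\mu|_U$. Then $f$ is exceptional.
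\end{thb}

The third was proved by Eremenko \cite{E1}. Another proof is in \cite{BuE}.

\begin{thc}
Let $X$ be $\C$ or $\C\setminus\{0\}$, and let $R$ be a rational map of degree at least two with $R(X)\subset X$. If a transcendental meromorphic function $G$ on $X$ satisfies $f\circ G=G\circ R$, then $f$ is a Latt\`es map.
\end{thc}

The last one is due to Bishop and Jones \cite[Theorem 1.1]{BJ}. A continuum $E\subset\C$ is {\em $\beta$-wiggly} if there are no $x\in E$ and $0<r<\frac12\diam E$ such that $\{z\in E\,;\,|z-x|\le r\}$ lies within distance $\beta r$ of a line.

\begin{thd}
For every $\beta>0$ there is $\varepsilon>0$ such that all $\beta$-wiggly continua have Hausdorff dimension at least $1+\varepsilon$.
\end{thd}

\subsection{Curves in Semi-Hyperbolic Sets}
Our main result says that finitely many arcs of real type account for all rectifiable curves. No invariance of the curves is assumed.

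\begin{Th}\label{main}
Let $f$ be a nonexceptional rational map and $\Lambda\ne\hC$ a semi-hyperbolic set for $f$. There are arcs of real type $\Gamma_j=G_j(I_j)\subset\Lambda$, $1\le j\le l$, where possibly $l=0$, with the following properties.
\begin{itemize}
\item[(1)] On every rectifiable curve in $\Lambda$, almost every point with respect to arc length is mapped into $\Gamma_1\cup\dots\cup\Gamma_l$ by an iterate of $f$.
\item[(2)] For every analytic curve $F:[a,b]\to\Lambda$ there are $n$, $j$ and an analytic map $h:[a,b]\to I_j$ such that $f^n\circ F=G_j\circ h$.
\item[(3)] For every $C^1$ curve $F:[a,b]\to\Lambda$ with nowhere vanishing derivative, the set $\bigcup_{n\ge 0}f^n(F([a,b]))$ lies in a real algebraic curve.
\item[(4)] If $l=0$, then no arc in $\Lambda$ has a one-sided tangent at any point, and there is $\varepsilon>0$ such that every continuum in $\Lambda$ has Hausdorff dimension at least $1+\varepsilon$.
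\end{itemize}
\end{Th}

\begin{Cor}\label{cor1}
For a semi-hyperbolic rational map $f$ with $J(f)\ne\hC$, each of the statements below implies the others:
\begin{itemize}
\item[(a)] $J(f)$ contains a rectifiable curve;
\item[(b)] $J(f)$ contains an arc having a one-sided tangent at some point;
\item[(c)] $J(f)$ contains continua of Hausdorff dimension arbitrarily close to $1$;
\item[(d)] $J(f)$ contains an arc of real type.
\end{itemize}
Every component of $J(f)$ containing a rectifiable curve is eventually periodic. If $f(z)=z^2+c$ with $c\notin\R$, then none of (a)--(d) holds.
\end{Cor}

Ratner \cite{R} and Shah \cite{Sh} proved that a geodesic plane in a closed hyperbolic $3$-manifold is closed or dense. This is a statement about orbits of circles under a Kleinian group; see \cite{MMO} for a class of convex cocompact groups. Semi-hyperbolic maps correspond to convex cocompact groups in Sullivan's dictionary \cite{LM}, and for them we obtain a similar dichotomy.

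\begin{Cor}\label{cor2}
Let $f$ be semi-hyperbolic and not a Latt\`es map; the case $J(f)=\hC$ is allowed. The union of the forward images of a regular $C^1$ arc in $J(f)$ is either dense in $\hC$ or contained in a real algebraic curve.
\end{Cor}

Latt\`es maps must be excluded, since they can have transcendental invariant analytic curves \cite[Example 2]{E2}. A restriction on recurrent critical points is also needed: there are quadratic polynomials $z^2+c$, $c\notin\R$, with a Siegel disk bounded by a $C^\infty$ curve \cite{ABC}, and these satisfy (a) but not (d). We do not treat sets containing parabolic points.

The algebraic curves in Theorem \ref{main} are produced by the method of Brudnyi \cite{Br}. He showed that every analytic curve has a universal factorization $G\circ h$, with $h$ circle-valued and $G$ generically injective. To do so he placed the curve in a complex curve, normalized the latter, lifted complex conjugation to an antiholomorphic involution, and uniformized. In Section 3 we apply this construction to all blow-ups of curves in $\Lambda$ simultaneously. By universality $f$ acts on the resulting Riemann surfaces, and on the periodic ones $G$ turns out to be rational. Related surfaces were attached to a local conjugacy by Inou \cite{I} and to an invariant curve by Eremenko \cite{E2}.

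Since our curves are not invariant, we have to show that only finitely many surfaces occur. Choose the coordinate so that $\Lambda\subset\C$. We say that a set $S\subset\C$ is {\em tangent to} $\Lambda$ if there are $x_k\in\C$ and nonzero complex numbers $\rho_k\to0$ such that
\begin{equation}\label{tangent}
\dist(x_k+\rho_k\zeta,\Lambda)=o(|\rho_k|)\qquad\text{for every }\zeta\in S.
\end{equation}
The finiteness will be deduced from the next result.

\begin{Th}\label{lines}
If $f$ is nonexceptional and $\Lambda\subset\C$ is semi-hyperbolic, then the union of two distinct parallel lines is not tangent to $\Lambda$.
\end{Th}

\section{Proof of Theorem \ref{lines}}
\subsection{} In Sections 2 and 3, $f$ is nonexceptional and $\Lambda\subset\C$ is semi-hyperbolic. We write $D(z,r)$ for open Euclidean disks and $\Di:=D(0,1)$. We begin by constructing a compact family of rescaled iterates, in the spirit of \cite{LM}.

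Fix a disk $\Omega$ containing the $1$-neighbourhood of $\Lambda$. There are $r_0\in(0,1)$, $N\ge1$ and $B\ge 2$ with the following properties:
\begin{itemize}
\item[(i)] $f$ is holomorphic and $|f'|\le B$ in the $r_0$-neighbourhood of $\Lambda$;
\item[(ii)] for $y\in\Lambda$ and $n\ge0$, each component $W$ of $f^{-n}(D(y,r_0))$ is simply connected, satisfies $\deg(f^n|_W)\le N$, and omits $\infty$ if it meets $\Omega$.
\end{itemize}
To get (ii), apply Theorem 1 and the compactness of $\Lambda$, with $\varepsilon$ so small that a set of diameter $\varepsilon$ contains at most one critical value of $f$ and cannot meet both $\Omega$ and $\{\infty\}$. Simple connectivity then follows by induction on $n$.

Let $\cR$ be the closure, under locally uniform convergence of maps $\Di\to\hC$, of the set of maps $f^n\circ L$, where $n\ge0$ and $L$ is a nonconstant complex affine map with $L(\Di)\subset\Omega$. If $\varphi\in\cR$, then $f\circ\varphi\in\cR$, and $\varphi(z+\rho\,\cdot)\in\cR$ whenever $|z|+|\rho|\le1$. Put $\osc\varphi:=\sup_\Di|\varphi-\varphi(0)|$.

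\begin{Lm}\label{ext}
There is $r\in(0,r_0/2)$ such that every $\varphi\in\cR$ with $\varphi(0)\in\Lambda$ and $\osc\varphi\le r$ extends holomorphically to $D(0,2)$ and satisfies $|\varphi-\varphi(0)|\le r_0$ there.
\end{Lm}
\begin{proof}
Let $y=\varphi(0)$. The maps $f^n\circ L$ sufficiently close to $\varphi$ send $D(0,\frac12)$ into $D(y,2r)$. By Montel's theorem it is enough to show that they send $D(0,2)$ into $D(y,r_0)$.

Let $W$ be the component of $f^{-n}(D(y,r_0))$ containing $L(D(0,\frac12))$, and let $\chi:\Di\to W$ be conformal with $\chi(0)=L(0)$. Then $(f^n\circ\chi-y)/r_0$ is a Blaschke product of degree at most $N$. Its modulus is less than $2r/r_0$ on the connected set $\chi^{-1}(L(D(0,\frac12)))$, which contains $0$. Hence this set is covered by at most $N$ disks of pseudohyperbolic radius $(2r/r_0)^{1/N}$. If $r$ is small in terms of $r_0$ and $N$, it therefore lies in $D(0,\frac1{20})$. Koebe's growth theorem gives $|L'|/2\le|\chi'(0)|/16$, and the one-quarter theorem gives $L(D(0,2))\subset W$.
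\end{proof}

Thus the family
\[
\cK:=\{\varphi\in\cR\,;\ \varphi(0)\in\Lambda,\ r/B\le\osc\varphi\le r\}
\]
is compact under uniform convergence on the closed unit disk. Its members are nonconstant, and their derivatives of any fixed order are uniformly bounded on $\Di$.

\begin{Lm}\label{zoom}
{\rm (a)} If $x\in\Lambda$ and $0<|\rho|\le r$, then $f^n(x+\rho\,\cdot)\in\cK$ for some $n\ge0$.

{\rm (b)} If $\varphi\in\cK$, $|z|\le\frac12$, $\varphi(z)\in\Lambda$ and $0<\rho\le\frac14$, then $f^m\circ\varphi(z+\rho\,\cdot)\in\cK$ for some $m\ge0$ which is bounded above in terms of $\rho$ alone.

In both cases the exponent tends to infinity as $\rho\to0$.
\end{Lm}
\begin{proof}
Let $\psi$ be $x+\rho\,\cdot$ or $\varphi(z+\rho\,\cdot)$. Then $\psi\in\cR$ is nonconstant, $\psi(0)\in\Lambda$ and $\osc\psi\le r$; in case (b) we use the Cauchy estimate $|\varphi'|\le4r$ on $D(0,\frac34)$. As $\psi(\Di)$ is a neighbourhood of a point of $J(f)$, the iterates of $f$ are not uniformly bounded on it. So there is a least $m$ with $\osc(f^m\circ\psi)\ge r/B$, and $f^m\circ\psi\in\cK$ by (i).

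If these $m$ were unbounded in case (b) for a fixed $\rho$, the compactness of $\cK$ would give a map $\psi$ of the same form with $\osc(f^m\circ\psi)\le r/B$ for all $m$. This is impossible for the reason just given. The last assertion follows from $r/B\le B^m\osc\psi$.
\end{proof}

\begin{Lm}\label{tan}
{\rm (a)} Closures and nonconstant complex affine images of tangent sets are tangent. A set is tangent if all its finite subsets are.

{\rm (b)} If $S$ is tangent and $0\in S$, then $\varphi(S\cap\Di)\subset\Lambda$ for some $\varphi\in\cK$.

{\rm (c)} A tangent set has empty interior.
\end{Lm}
\begin{proof}
(a) Affine invariance is clear. The functions $\zeta\mapsto\dist(x+\rho\zeta,\Lambda)/|\rho|$ are $1$-Lipschitz, so \eqref{tangent} passes to the closure. For the last claim, apply a diagonal argument to a countable dense subset of $S$.

(b) Since $0\in S$, we may move $x_k$ by $o(|\rho_k|)$ and assume $x_k\in\Lambda$. Let $\varphi$ be a limit of a subsequence of maps $f^{n_k}(x_k+\rho_k\,\cdot)\in\cK$. For $\zeta\in S\cap\Di$ there are $\zeta_k\to\zeta$ with $x_k+\rho_k\zeta_k\in\Lambda$. As $\Lambda$ is closed and forward invariant, $\varphi(\zeta)\in\Lambda$.

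(c) Otherwise, by (a) and (b), $\Lambda$ contains a nonempty open set. This set lies in $J(f)$, so the union of its forward images is dense in $\hC$. This contradicts $\Lambda\ne\hC$.
\end{proof}

By compactness, $\max_{[-1/8,1/8]}|\varphi'|$ has a positive lower bound on $\cK$. Since $\varphi''$ is uniformly bounded, there is $\gamma\in(0,\frac18)$ such that for each $\varphi\in\cK$ we can fix $a(\varphi)\in[-\frac18,\frac18]$ with
\begin{equation}\label{good}
\varphi\ \text{ injective and }\ |\varphi'|\ge\gamma\quad\text{on }D(a(\varphi),2\gamma).
\end{equation}
Let
\[
\cL:=\{\varphi(s+\cdot)\,;\ \varphi\in\cK,\ s\in[-\tfrac14,\tfrac14],\ \varphi(s)\in\Lambda,\ |\varphi'(s)|\ge\gamma\}.
\]
We regard $\cL$ as a set of functions on the closure of $D(0,\frac12)$. It is compact in the uniform norm $\|\cdot\|$. Levin's theorem is used only in the next lemma; compare its use in \cite{DFG}.

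\begin{Lm}\label{levin}
There is $\eta>0$ such that if $\varphi,\psi\in\cL$, $\|\varphi-\psi\|\le\eta$ and $f^m\circ\varphi=f^n\circ\psi$, then $\varphi=\psi$ and $m=n$.
\end{Lm}
\begin{proof}
If $\varphi=\psi$, then $f^m=f^n$ and so $m=n$. Hence, if the lemma fails, there are $\varphi_k\ne\psi_k$ in $\cL$ with a common limit $\varphi$ and with $f^{m_k}\circ\varphi_k=f^{n_k}\circ\psi_k$. Since $\varphi'(0)\ne0$, for large $k$ the maps $\sigma_k:=\psi_k\circ\varphi_k^{-1}$ are defined on a fixed disk $U$ centered at $\varphi(0)\in J(f)$. They differ from the identity and converge to it, so they form an infinite normal family without constant limits. From $f^{n_k}\circ\sigma_k=f^{m_k}$ we get $\sigma_k^{-1}(J(f))=J(f)\cap U$ and $\sigma_k^*\mu=d^{m_k-n_k}\mu|_U$. This contradicts Theorem 2.
\end{proof}

\subsection{} Assume now that Theorem \ref{lines} is false. Then $\R+i\{0,1\}$ is tangent to $\Lambda$. By Lemma \ref{tan}(a) and Zorn's lemma there is a {\em maximal} set $C\subset\R$ such that $\{0,1\}\subset C$ and $\R+iC$ is tangent. By the same lemma, $C$ is closed and contains no interval.

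The increasing affine maps $A$ of $\R$ with $A(C)=C$ form a closed subgroup of the affine group. {\em This subgroup is discrete.} Otherwise it would contain a nontrivial one-parameter group, and the orbit of $0$ or of $1$ under that group would be an interval in $C$.

For $\delta>0$ let $\cL_\delta$ consist of those $\varphi\in\cL$ that map $D(0,\frac12)\cap(\R+i\delta C)$ into $\Lambda$. For $\delta,\varepsilon\in(0,\frac12)$ we call a pair $\varphi,\psi\in\cL$ {\em $(\delta,\varepsilon)$-close} if there is $z\in\C$ with
\begin{equation}\label{close}
|z|\le\varepsilon\delta,\qquad\psi(z)=\varphi(0),\qquad\left|\frac{\psi'(z)}{\varphi'(0)}-1\right|\le\varepsilon .
\end{equation}
The next lemma says that for small $\delta$ this condition at one point almost determines a map in $\cL_\delta$. We follow two nearby families of curves until they have drifted a prescribed distance apart. This device comes from Margulis's work on unipotent flows \cite{Mar}, with the maximal set $C$ playing the part of his minimal sets.

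\begin{Lm}\label{drift}
Let $\delta_k,\varepsilon_k\to0$, and let $\varphi_k,\psi_k\in\cL_{\delta_k}$ be $(\delta_k,\varepsilon_k)$-close. If $\varphi_k\to\varphi$ and $\psi_k\to\psi$, then $\varphi=\psi$.
\end{Lm}
\begin{proof}
We have $\varphi(0)=\psi(0)$ and $\varphi'(0)=\psi'(0)\ne0$. So for a small $b>0$ and large $k$ the maps $h_k:=\psi_k^{-1}\circ\varphi_k$ are defined on $D(0,2b)$, take values in $D(0,\frac14)$, and converge to $h:=\psi^{-1}\circ\varphi$. We may assume that $\varphi'$ has no zeros in $D(0,2b)$. Put
\[
\Delta_k(t):=\frac{|\Ima h_k(t)|}{\delta_k}+|h_k'(t)-1|,\qquad t\in[0,b].
\]
By \eqref{close}, $\Delta_k(0)\to0$.

Suppose $h$ is not the identity. Since $h(0)=0$, the number $\theta_0:=\max_{[0,b]}|h'-1|$ is positive. Fix $0<\theta<\min(\theta_0,1)$. For large $k$ there is a least $t_k\in[0,b]$ with $\Delta_k(t_k)=\theta$. Along a subsequence, $t_k\to t_*$ and $\Ima h_k(t_k)/\delta_k\to\beta$. With $\alpha:=h'(t_*)$ we obtain
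\begin{equation}\label{theta}
|\beta|+|\alpha-1|=\theta .
\end{equation}
If $t_*=0$, then $\alpha=1$. If $t_*>0$, then $h$ is real on $[0,t_*]$, because $|\Ima h_k|\le\theta\delta_k$ on $[0,t_k]$. In both cases $\alpha$ is real, and $\alpha>0$ by \eqref{theta}. Let $A(y):=\alpha y+\beta$.

Set $x_k:=\varphi_k(t_k)$ and $\rho_k:=\delta_k\varphi'(t_*)$. For fixed $\zeta\in\C$ we have
\begin{align*}
\varphi_k(t_k+\delta_k\zeta)&=x_k+\rho_k\zeta+o(\delta_k),\\
h_k(t_k+\delta_k\zeta)&=\operatorname{Re}h_k(t_k)+\delta_k(\alpha\zeta+i\beta)+o(\delta_k).
\end{align*}
If $\Ima\zeta\in C$, then $\varphi_k(t_k+\delta_k\zeta)\in\Lambda$ for large $k$. If $A(\Ima\zeta)\in C$, then $h_k(t_k+\delta_k\zeta)$ is within $o(\delta_k)$ of $\R+i\delta_kC$. Its image under $\psi_k$, which is $\varphi_k(t_k+\delta_k\zeta)$, is then within $o(\delta_k)$ of $\Lambda$. Thus $\R+i\bigl(C\cup A^{-1}(C)\bigr)$ is tangent, and $A^{-1}(C)\subset C$ by maximality. By affine invariance $A^{-1}(C)$ is maximal as well, so $A^{-1}(C)=C$.

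As $\theta$ can be arbitrarily small, \eqref{theta} contradicts the discreteness of the group preserving $C$.
\end{proof}

Split $\cL$ into $K$ sets of diameter at most $\eta$, called {\em cells}. Put $M:=(K+2)/\gamma$, and let $m_0$ be the bound in Lemma \ref{zoom}(b) for $\rho=1/M$. We show that, inside a cell, closeness is inherited from a magnification by the factor $M$, with no loss in $\varepsilon$.

\begin{Lm}\label{back}
There is $\varepsilon\in(0,\gamma)$ with the following property. Let $0<M\delta\le\varepsilon$, let $\varphi,\psi\in\cL$ lie in the same cell, and let $0\le m,n\le m_0$. If the maps
\[
\varphi^+:=f^m\circ\varphi(\cdot/M),\qquad\psi^+:=f^n\circ\psi(\cdot/M)
\]
belong to $\cL_{M\delta}$ and are $(M\delta,\varepsilon)$-close, then $\varphi,\psi$ are $(\delta,\varepsilon)$-close.
\end{Lm}
\begin{proof}
Suppose there are counterexamples $\varphi_k,\psi_k,\delta_k$ with $\varepsilon_k\to0$. We may assume that $m$ and $n$ do not depend on $k$, and that $\varphi_k\to\varphi$ and $\psi_k\to\psi$. By Lemma \ref{drift}, $\varphi_k^+$ and $\psi_k^+$ have the same limit, so $f^m\circ\varphi=f^n\circ\psi$. Lemma \ref{levin} gives $\varphi=\psi$ and $m=n$. Since $|(\varphi_k^+)'(0)|\ge\gamma$, the point $\varphi(0)$ is not critical for $f^m$, and $f^m$ is injective near it.

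Let $z_k$ be as in \eqref{close} for the pair $\varphi_k^+,\psi_k^+$. The points $\psi_k(z_k/M)$ and $\varphi_k(0)$ tend to $\varphi(0)$ and have the same image under $f^m$. So they coincide for large $k$, and the chain rule gives
\[
\frac{\psi_k'(z_k/M)}{\varphi_k'(0)}=\frac{(\psi_k^+)'(z_k)}{(\varphi_k^+)'(0)}.
\]
Also $|z_k/M|\le\varepsilon_k\delta_k$. Thus $\varphi_k,\psi_k$ are $(\delta_k,\varepsilon_k)$-close, contrary to their choice.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem \ref{lines}]
We reach a contradiction by counting. Fix $\varepsilon$ from Lemma \ref{back}. Since $\cL$ is compact and $|\varphi'(0)|\ge\gamma$ on $\cL$, we can split $\cL$ into a finite number $K_1$ of {\em small cells} so that any two maps in the same small cell are $(\varepsilon,\varepsilon)$-close. Choose $k$ with
\begin{equation}\label{count}
(K+1)^k>K_1K^k,
\end{equation}
and put $\delta_j:=\varepsilon M^{j-k}$ for $0\le j\le k$.

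To each word $v$ of length $j\le k$ in the alphabet $\{1,\dots,K+1\}$ we attach a map $\varphi_v\in\cK$ sending $\Di\cap(\R+i\delta_jC)$ into $\Lambda$. For the empty word, Lemma \ref{tan}(b) provides $\varphi_\emptyset$. Given $\varphi_v$ and a letter $q$, we use Lemma \ref{zoom}(b) to define
\[
\varphi_{vq}(\zeta):=f^m\circ\varphi_v\Bigl(a(\varphi_v)+\frac{q+\zeta}{M}\Bigr),\qquad m\le m_0.
\]
The lemma applies because $0\in C$, so that $\varphi_v((-1,1))\subset\Lambda$.

Let $w=q_1\dots q_k$ be a word of length $k$, and let $w_j:=q_1\dots q_j$. Define real numbers $s_j=s_j(w)$ by
\[
s_k:=a(\varphi_w),\qquad s_{j-1}:=a(\varphi_{w_{j-1}})+\frac{q_j+s_j}{M}.
\]
By downward induction, $|s_j-a(\varphi_{w_j})|\le\gamma$ and $|s_j|\le\frac14$. Hence, by \eqref{good}, the maps $\psi^w_j:=\varphi_{w_j}(s_j+\cdot)$ belong to $\cL_{\delta_j}$. For $1\le j\le k$ they satisfy
\begin{equation}\label{chain}
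\psi^w_j=f^m\circ\psi^w_{j-1}(\cdot/M)\qquad\text{with some }m\le m_0 .
\end{equation}
If two words $w,w'$ first differ at the $j$th letter, then $|s_{j-1}(w)-s_{j-1}(w')|\ge1/(2M)$. Consequently
\begin{equation}\label{sep}
|s_0(w)-s_0(w')|\ge\tfrac12M^{-k}\qquad\text{for }w\ne w'.
\end{equation}

By \eqref{count} there are $w\ne w'$ such that $\psi_j^w,\psi_j^{w'}$ lie in the same cell for each $0\le j<k$, and $\psi_k^w,\psi_k^{w'}$ lie in the same small cell. The last pair is $(\delta_k,\varepsilon)$-close. Applying Lemma \ref{back} and \eqref{chain} $k$ times, we find that $\psi_0^w,\psi_0^{w'}$ are $(\delta_0,\varepsilon)$-close. In particular,
\[
\varphi_\emptyset(s_0(w')+z)=\varphi_\emptyset(s_0(w))\qquad\text{for some }z\text{ with }|z|\le\varepsilon^2M^{-k}.
\]
Both arguments lie in $D(a(\varphi_\emptyset),2\gamma)$, where $\varphi_\emptyset$ is injective. Therefore $|s_0(w)-s_0(w')|\le\varepsilon^2M^{-k}$, which contradicts \eqref{sep}.
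\end{proof}

\section{Proof of Theorem \ref{main}}
\subsection{} We may assume that $\Lambda\subset\C$. Consider the compact, possibly empty, family
\[
\cZ:=\{\varphi\in\cK\,;\ \varphi((-1,1))\subset\Lambda\}.
\]
Theorem \ref{lines} implies that the curves parametrized by $\cZ$ are isolated in the following sense.

\begin{Lm}\label{isol}
Let $\varphi_k\in\cK$ converge to $\varphi\in\cZ$, and let $t_0\in(-1,1)$ satisfy $\varphi'(t_0)\ne0$. For large $k$ define $h_k:=\varphi^{-1}\circ\varphi_k$ on a fixed disk $U$ centered at $t_0$, so that $h_k\to{\rm id}$.

{\rm (a)} Suppose $\zeta_k\to t_0$, $u_k\to1$, and $\dist(\varphi_k(\zeta_k+u_kt),\Lambda)=o(|t|)$ as $t\to0$ in $\R$, uniformly in $k$. Then $h_k(\zeta_k)\in\R$ for all large $k$.

{\rm (b)} If all $\varphi_k$ belong to $\cZ$, then $h_k(U\cap\R)\subset\R$ for all large $k$.
\end{Lm}
\begin{proof}
(a) Suppose that along a subsequence $h_k(\zeta_k)=\xi_k+i\delta_k$ with real $\xi_k$ and real $\delta_k\ne0$. Then $\xi_k\to t_0$ and $\delta_k\to0$. Put $x_k:=\varphi(\xi_k)$ and $\rho_k:=\delta_k\varphi'(t_0)$. For fixed $t\in\R$,
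\begin{align*}
\varphi(\xi_k+\delta_kt)&=x_k+\rho_kt+o(|\rho_k|),\\
\varphi_k(\zeta_k+u_k\delta_kt)&=x_k+\rho_k(t+i)+o(|\rho_k|).
\end{align*}
The first point lies in $\Lambda$ and the second is within $o(|\rho_k|)$ of $\Lambda$. So $\R+i\{0,1\}$ is tangent, contrary to Theorem \ref{lines}.

(b) If $h_k$ is not real on $U\cap\R$, then by analyticity it takes nonreal values at real points arbitrarily near $t_0$. If this happened for infinitely many $k$, it would contradict (a) with $u_k=1$.
\end{proof}

\subsection{} We now carry out the construction of \cite[Section 2]{Br}, with the complex curves continued analytically as far as possible.

Let $\cX$ be the set of all irreducible germs of complex curves in $\hC^2$, and let $\nu:\cX\to\hC^2$ send a germ to its base point. Each germ has an injective holomorphic parametrization by a disk, its normalization, and every nonconstant holomorphic germ with values in it factors through this parametrization. The normalizations thus serve as charts making $\cX$ a one-dimensional complex manifold, with uncountably many components. It is Hausdorff, because two distinct irreducible germs at a point have representatives meeting only at that point.

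The map $\nu$ has the following universal property. Every nonconstant holomorphic map $u$ from a connected Riemann surface to $\hC^2$ has a unique holomorphic lift to $\cX$; the lift sends $t$ to the image of the germ of $u$ at $t$.

For a meromorphic function $\varphi$ write $\varphi^*(\zeta):=\overline{\varphi(\bar\zeta)}$ and $\hat\varphi:=(\varphi,\varphi^*)$. Put
\[
\Phi(z,w):=(f(z),f^*(w)),\qquad\kappa(z,w):=(\bar w,\bar z).
\]
These two maps commute, and $\Phi$ is finite of degree $d^2$. They induce a holomorphic map $T:\cX\to\cX$ and an antiholomorphic involution $\tau$ of $\cX$ with
\[
\nu\circ T=\Phi\circ\nu,\qquad\nu\circ\tau=\kappa\circ\nu,\qquad T\circ\tau=\tau\circ T .
\]
Let $G$ be the first coordinate of $\nu$. Then
\begin{equation}\label{semi}
G\circ T=f\circ G,\qquad\nu=(G,\overline{G\circ\tau}).
\end{equation}

Each fibre of $T$ has at most $d^2$ points. Indeed, let $x_1,\dots,x_q$ be distinct preimages of $x$. Since $T$ is open, a point $x'\ne x$ sufficiently near $x$ has preimages $x_i'\ne x_i$ near each $x_i$. The points $\nu(x_i')$ are distinct, because the germs $x_i$ are distinct, and they all lie in $\Phi^{-1}(\nu(x'))$.

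For $\varphi\in\cZ$ let $\tilde\varphi:\Di\to\cX$ be the lift of $\hat\varphi$, and let $X_\varphi$ be the component of $\cX$ containing its image. We have $\varphi=G\circ\tilde\varphi$ and $\tau(\tilde\varphi(\zeta))=\tilde\varphi(\bar\zeta)$. So $G$ is nonconstant on $X_\varphi$, and $\tau$ preserves $X_\varphi$ and fixes $\tilde\varphi((-1,1))$ pointwise. A component $X$ of $\cX$ is called {\em periodic} if $T^p(X)\subset X$ for some $p\ge1$.

\begin{Proposition}\label{surf}
{\rm (a)} There are only finitely many surfaces $X_\varphi$, $\varphi\in\cZ$. Each of them is mapped by an iterate of $T$ into a periodic one among them.

{\rm (b)} A periodic surface $X_\varphi$ can be identified with $\hC$ so that $\tau$ becomes complex conjugation.
\end{Proposition}
\begin{proof}
(a) Let $\varphi_k\to\psi$ in $\cZ$. By Lemma \ref{isol}(b), for large $k$ we have $\varphi_k=\psi\circ h_k$ on a disk $U$ with real center, where $h_k^*=h_k$ and $h_k\to{\rm id}$. Hence $\hat\varphi_k=\hat\psi\circ h_k$, and by the uniqueness of lifts
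\begin{equation}\label{conv}
\tilde\varphi_k=\tilde\psi\circ h_k\to\tilde\psi\qquad\text{on }U.
\end{equation}
In particular, $X_{\varphi_k}=X_\psi$ for large $k$. So the map $\varphi\mapsto X_\varphi$ is locally constant on the compact space $\cZ$, and it takes finitely many values.

Now let $\varphi\in\cZ$ and $t\in[-\frac12,\frac12]$. Lemma \ref{zoom}(b) gives $m_k\to\infty$ such that $\varphi_k:=f^{m_k}\circ\varphi(t+\cdot/k)\in\cZ$. Then
\begin{equation}\label{blow}
\tilde\varphi_k=T^{m_k}\circ\tilde\varphi(t+\cdot/k),
\end{equation}
so $T^{m_k}(X_\varphi)\subset X_{\varphi_k}$. Some surface occurs as $X_{\varphi_k}$ for two different values of $m_k$, and this surface is periodic.

(b) Let $X=X_\varphi$ be periodic, let $p$ be twice a period, and put $R:=T^p|_X$. In \eqref{blow} pass to a subsequence along which $\varphi_k$ converges and $m_k$ is constant modulo $p$, and compose with a fixed iterate of $T$. By \eqref{conv} we obtain, for each $t\in[-\frac12,\frac12]$, integers $n_k$ and a disk $U$ such that along this subsequence
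\begin{equation}\label{noncon}
R^{n_k}\circ\tilde\varphi(t+\cdot/k)\ \text{ converges to a nonconstant map }U\to X .
\end{equation}
By the Schwarz--Pick lemma, $X$ is not hyperbolic. It is not a torus, since otherwise the relation $f^p\circ G=G\circ R$ would make $f^p$ a Latt\`es map.

Suppose that $X$ is $\C$ or $\C\setminus\{0\}$. As $R$ has finite fibres, it is rational by Picard's theorem. If $\deg R=1$, then $R$ is the square of an automorphism of $X$, so in a suitable coordinate $R(z)=z+\beta$ or $R(z)=\lambda z$. Choose $t$ with $\tilde\varphi(t)\ne0$. The maps in \eqref{noncon} then have the form
\[
\tilde\varphi(t)+n_k\beta+O(1/k)\qquad\text{or}\qquad\lambda^{n_k}\bigl(\tilde\varphi(t)+O(1/k)\bigr),
\]
and any finite limit of such maps is constant. Hence $\deg R\ge2$, and $G|_X$ is rational by Theorem 3 applied to $f^p$. The involution $\tau|_X$ extends to $\hC$. By \eqref{semi}, $\nu|_X$ therefore extends to a holomorphic map $\hC\to\hC^2$. Its lift is a nonconstant holomorphic map $\hC\to X\subset\C$, which is absurd.

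By the uniformization theorem, $X$ is a sphere. An antiholomorphic involution of the sphere that has a fixed point is M\"obius conjugate to $z\mapsto\bar z$.
\end{proof}

On a periodic surface $X=X_\varphi$, identified with $\hC$ in this way, $G_X:=G|_X$ is a rational function. If $p$ is a period, then $T^p|_X$ is a rational function commuting with $z\mapsto\bar z$, so it has real coefficients. By \eqref{semi}, $G_X(I)$ is an arc of real type for every nondegenerate component $I$ of $\hR\cap G_X^{-1}(\Lambda)$.

We select finitely many of these arcs. For each of the surfaces $X_\varphi$ fix an integer $m$ and a periodic surface $X$ as in Proposition \ref{surf}(a), with $T^m(X_\varphi)\subset X$. The set $T^m\circ\tilde\varphi((-1,1))$ is connected and lies in $\hR\cap G_X^{-1}(\Lambda)$. Its image under $G_X$ is $f^m\circ\varphi((-1,1))$. Since $\cZ$ is compact and only finitely many $m$ occur, the diameter of this image has a positive lower bound independent of $\varphi$. So the sets $T^m\circ\tilde\varphi((-1,1))$ have spherical lengths bounded below, and they lie in finitely many components of the sets $\hR\cap G_X^{-1}(\Lambda)$.

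Denote these components by $I_1,\dots,I_l$. Let $X_j$ be the surface containing $I_j$, let $G_j:=G|_{X_j}$ and $\Gamma_j:=G_j(I_j)$, and put $\Gamma:=\bigcup_j\Gamma_j$. Then $l=0$ exactly when $\cZ=\emptyset$, and
\begin{equation}\label{absorb}
\text{for every }\varphi\in\cZ\text{ there is }m\ge0\text{ with }f^m\circ\varphi((-1,1))\subset\Gamma .
\end{equation}

\subsection{} To prove (1) and (2) we compare an arbitrary curve with its blow-ups. Let $F:[a,b]\to\Lambda$ be a curve. Let $E\subset(a,b)$ be a compact set on which $F'$ exists, is continuous and does not vanish, and such that
\begin{equation}\label{unif}
F(s+t)=F(s)+F'(s)t+o(t)\qquad\text{uniformly in }s\in E.
\end{equation}
For $s_0\in E$ put $L_k(\zeta):=F(s_0)+F'(s_0)\zeta/k$. By Lemma \ref{zoom}(a) there are $n_k\to\infty$ with $\varphi_k:=f^{n_k}\circ L_k\in\cK$. We restrict $k$ to a subsequence along which $\varphi_k$ converges to a map $\varphi$. Since $L_k^{-1}(F(s_0+t/k))\to t$ for real $t$, we have $\varphi\in\cZ$.

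\begin{Lm}\label{hit}
Let $t_0\in(-1,1)$ with $\varphi'(t_0)\ne0$, and let $s_k\in E$ satisfy $k(s_k-s_0)\to t_0$. Then $f^{n_k}(F(s_k))\in\varphi((-1,1))$ for all large $k$.
\end{Lm}
\begin{proof}
We have $\zeta_k:=L_k^{-1}(F(s_k))\to t_0$ and $u_k:=F'(s_k)/F'(s_0)\to1$. By \eqref{unif},
\[
L_k^{-1}(F(s_k+t/k))=\zeta_k+u_kt+o(t)\qquad\text{as }t\to0,
\]
uniformly in $k$. The maps $\varphi_k$ are uniformly Lipschitz and send the left-hand side into $\Lambda$. So Lemma \ref{isol}(a) applies.
\end{proof}

\begin{proof}[Proof of (1)]
Let $F$ be parametrized by arc length, so that $|F'|=1$ almost everywhere. Suppose that the Borel set of those $s$ for which the orbit of $F(s)$ misses $\Gamma$ has positive measure. By the theorems of Lusin and Egorov, it contains a compact set $E$ of positive measure with the properties listed above. Let $s_0\in E$ be a density point of $E$, construct $\varphi$, and choose $t_0\in(-1,1)$ with $\varphi'(t_0)\ne0$. By density there are $s_k\in E$ with $k(s_k-s_0)\to t_0$. Lemma \ref{hit} and \eqref{absorb} show that for large $k$ the orbit of $F(s_k)$ meets $\Gamma$, a contradiction.
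\end{proof}

\begin{proof}[Proof of (2)]
By (1) there are $n$ and $j$ such that $\psi:=f^n\circ F$ takes values in $\Gamma_j$ at infinitely many points. So there are distinct $t_k\to t_*$ in $[a,b]$ and points $y_k\to y_*$ in $I_j$ with $\psi(t_k)=G_j(y_k)$. By \eqref{semi}, $\hat\psi(t_k)=\nu(y_k)$.

Let $h$ be the lift of $\hat\psi$ to $\cX$, defined on a connected complex neighbourhood of $[a,b]$. The irreducible germs $h(t_*)$ and $y_*$ have the same base point, and this point is not isolated in their intersection. Hence $h(t_*)=y_*$, and $h$ takes values in $X_j$. Thus $\psi=G_j\circ h$. The set $h([a,b])$ is connected, is fixed pointwise by $\tau$, lies in $G_j^{-1}(\Lambda)$ and contains $y_*$. So it lies in $I_j$.
\end{proof}

\subsection{}
\begin{proof}[Proof of (3)]
By (1), $\cZ\ne\emptyset$. The union of all forward images under $\Phi$ of the algebraic curves $\nu(X_j)$ is a finite union, hence an algebraic curve which $\Phi$ maps into itself. Let $V$ be its preimage under a sufficiently high iterate of $\Phi$. Then $V$ is an algebraic curve, $\Phi(V)\subset V$, and $\hat\varphi(\Di)\subset V$ for all $\varphi\in\cZ$. Write $\iota(z):=(z,\bar z)$, and let $Q_n$ be the closure of the interior of
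\[
S_n:=\{s\in[a,b]\,;\ \iota(F(s))\in\Phi^{-n}(V)\}.
\]
The set $\iota^{-1}(\Phi^{-n}(V))$ is a proper real algebraic subset of $\hC$ which $f$ maps into itself. So it is enough to find $n$ with $Q_n=[a,b]$.

Let $s_0\in(a,b)$. Take for $E$ a closed interval with $s_0$ in its interior, and construct $L_k$, $\varphi_k$, $\varphi$ as in subsection 3.3. Choose $t_0\in(0,1)$ such that $\varphi'(t_0)\ne0$ and $\hat\varphi(t_0)$ is a nonsingular point of $V$. Near this point, $V$ is a graph over the first coordinate. Put
\[
P_k:=[\,s_0+t_0/k,\ s_0+t_0/k+1/k^2\,].
\]
Lemma \ref{hit} applies to every sequence $s_k\in P_k$. Therefore
\begin{equation}\label{Pk}
P_k\subset S_{n_k}\qquad\text{for all large }k.
\end{equation}
In particular, $Q_n\ne\emptyset$ for some $n$, which we now fix.

Suppose $Q_n\ne[a,b]$. After reversing the parameter if necessary, there is $s_0\in Q_n\cap(a,b)$ such that $Q_n$ misses some interval $(s_0,s_0+\varepsilon)$. Repeat the above construction at this $s_0$. Points of $S_n$ accumulate at $s_0$ from the left. So some irreducible local branch $Y$ of $\Phi^{-n}(V)$ at $\iota(F(s_0))$ contains points $\iota(F(s))$ with $s<s_0$ arbitrarily near $s_0$. The tangent line of $Y$ therefore has direction $(F'(s_0),\overline{F'(s_0)})$.

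Let $s_k\in P_k$ be arbitrary, and put $\zeta_k:=L_k^{-1}(F(s_k))$, so that $\zeta_k\to t_0$. The first projection is open on $Y$. In view of the direction of the tangent line, there are $w_k\to t_0$ with $(L_k(\zeta_k),L_k^*(w_k))\in Y$. Applying $\Phi^{n_k}$, where $n_k\ge n$, we get
\[
(\varphi_k(\zeta_k),\varphi_k^*(w_k))\in V.
\]
By \eqref{Pk}, also $(\varphi_k(\zeta_k),\varphi_k^*(\bar\zeta_k))\in V$. These two points tend to $\hat\varphi(t_0)$ and have the same first coordinate, so they coincide for large $k$. As the maps $\varphi_k^*$ are injective on a fixed neighbourhood of $t_0$, we obtain $w_k=\bar\zeta_k$, that is, $\iota(F(s_k))\in Y$. Since the $s_k$ were arbitrary, $P_k\subset S_n$ for large $k$. Hence $P_k\subset Q_n$, which contradicts the choice of $s_0$.
\end{proof}

\subsection{}
\begin{proof}[Proof of (4)]
Let $l=0$, so that $\cZ=\emptyset$. By Lemma \ref{tan}(b), $\R$ is not tangent to $\Lambda$. Every finite subset of $\R$ is an affine image of a subset of $[0,1]$. So, by Lemma \ref{tan}(a), the segment $[0,1]$ is not tangent either.

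If an arc in $\Lambda$ has a one-sided tangent of direction $u$ at a point $x$, then the intermediate value theorem gives $\dist(x+tu,\Lambda)=o(t)$ as $t\to0+$. This would make $[0,1]$ tangent.

Next, suppose that for each $k$ there is a continuum $E_k\subset\Lambda$ of diameter less than $1/k$ which is not $(1/k)$-wiggly. Let $x_k$ and $r_k$ witness this. The component of $\{z\in E_k\,;\,|z-x_k|\le r_k\}$ containing $x_k$ reaches the circle $|z-x_k|=r_k$ and lies within $r_k/k$ of a line. Choose $\rho_k$ of modulus $r_k$ parallel to that line and directed towards a point where the component meets the circle. Then \eqref{tangent} holds for $S=[0,1]$, again a contradiction.

Thus for some $k$ all continua in $\Lambda$ of diameter less than $1/k$ are $(1/k)$-wiggly. Every continuum has subcontinua of arbitrarily small diameter, so Theorem 4 gives the dimension bound.
\end{proof}

\section{Proofs of Corollaries \ref{cor1} and \ref{cor2}}
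\subsection{}
\begin{proof}[Proof of Corollary \ref{cor1}]
If $f$ is exceptional and $J(f)\ne\hC$, then $J(f)$ is a circle or a circular arc, and (a)--(d) all hold. Otherwise apply Theorem \ref{main} to $\Lambda=J(f)$. By (1) and (4), each of (a), (b), (c) implies $l\ge1$, and hence (d). Conversely, an arc of real type contains a regular analytic arc, so (d) implies (a), (b), (c).

Suppose that a component of $J(f)$ contains a rectifiable curve $F$. Apply (1) to all the curves $f^m\circ F$. The orbit of the component then visits, infinitely often, the finite set of components containing the arcs $\Gamma_j$. So it is eventually periodic.

Finally, let $f=f_c$, where $f_c(z)=z^2+c$ and $c\notin\R$. We show, without using semi-hyperbolicity, that $f$ has no arcs of real type. Suppose $f^p\circ G=G\circ R$ as in Definition \ref{def1}; we may take $p\ge2$. Sun \cite[Theorem A]{Su} proved that for a nonexceptional polynomial such a relation forces $G(\hR)$ to lie on a circle or a line. Then $f^p$ commutes with the reflection $\sigma$ in this circle or line. Since $\infty$ is the only totally invariant point of $f^p$, it is fixed by $\sigma$. So $\sigma(z)=\omega\bar z+\beta$, and
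\[
f_c^p(\omega z+\beta)=\omega f_{\bar c}^p(z)+\beta .
\]
With $q:=2^p$ we have
\[
f_c^p(z)=z^q+\frac q2\,c\,z^{q-2}+\left(\binom{q/2}{2}c^2+\frac q4\,c\right)z^{q-4}+\cdots .
\]
Comparing the coefficients of $z^{q-1}$, $z^q$, $z^{q-2}$ and $z^{q-4}$ gives in turn $\beta=0$, $\omega^q=\omega$, $\bar c=\omega^{-2}c$ and $\bar c=\omega^{-4}c$. Hence $\omega^2=1$ and $\bar c=c$, a contradiction.
\end{proof}

\subsection{}
\begin{proof}[Proof of Corollary \ref{cor2}]
If $f$ is exceptional, then $J(f)$ lies on a circle. Otherwise let $\Lambda$ be the closure of the union of the forward images of the arc. It is a semi-hyperbolic set. If $\Lambda\ne\hC$, then part (3) of Theorem \ref{main} applies.
\end{proof}

\end{document}
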